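\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{assumps}[thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Seifert fibred surgeries over the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if Dehn surgery on a knot in the $3$-sphere yields a Seifert fibred space over the projective plane, then there are at most two exceptional fibres. The bound is attained, and we determine every base orbifold of a Seifert fibred surgery whose underlying surface is not a sphere. The proof shows that the free product of three non-trivial cyclic groups and a free group of rank $k$ is not the normal closure of $k+1$ elements. For $k=0$ this is Howie's solution of the Scott--Wiegold problem. It follows that the group of $\RP^2(a_1,\dots,a_m)$ never has weight one when $m\ge 3$, which completes work of Hillman and Howie on these orbifolds.
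\end{abstract}

\maketitle

\section{Introduction}

For a knot $K\subset S^3$ and a slope $r$, let $K(r)$ denote the result of $r$-Dehn surgery on $K$. This paper concerns the following problem, which arises from the examples in \cite{KT}, \cite{MM} and \cite{EM}.

\begin{que}\label{que}
Which $2$-orbifolds occur as the base of a Seifert fibration of some $K(r)$? In particular, how many exceptional fibres can there be?
\end{que}

Since $H_1(K(r))$ is cyclic, the underlying surface of the base is $S^2$ or $\RP^2$. The known examples have at most four exceptional fibres in the first case and at most two in the second. Many exceptional fibres would give many disjoint, non-parallel incompressible tori. So Question \ref{que} is also related to Motegi's problem of bounding the number of such tori in surgeries on hyperbolic knots (see \cite{ET}).

We answer Question \ref{que} for the projective plane. In the notation $\RP^2(p,q)$ we allow $p$ or $q$ to equal $1$, in which case the corresponding cone point is absent.

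\begin{thm}\label{thm:main}
Let $\mathcal B$ be a closed $2$-orbifold whose underlying surface is not $S^2$. Then $\mathcal B$ is the base of a Seifert fibration of $K(r)$, for some knot $K\subset S^3$ and slope $r$, if and only if $\mathcal B=\RP^2(p,q)$ for coprime integers $p,q\ge 1$. In particular, a Seifert fibred surgery over $\RP^2$ has at most two exceptional fibres.
\end{thm}

All orbifolds in this paper are connected and have only cone points as singularities. The \emph{weight} of a group is the least number of elements whose normal closure is the whole group. The fundamental group of a surgery on an $n$-component link in $S^3$ is normally generated by $n$ meridians, so it has weight at most $n$. The obstruction in Theorem \ref{thm:main} is a case of the next result.

\begin{thm}\label{thm:orbifold}
Let $\mathcal B$ be a closed $2$-orbifold with underlying surface $B$ and $m\ge 3$ cone points.

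$(1)$ The weight of $\pi_1(\mathcal B)$ is at least $3-\chi(B)$.

$(2)$ Equality holds if $m\le 4$ and the orders of the cone points are pairwise coprime.

$(3)$ If a Seifert fibred space over $\mathcal B$ is obtained by surgery on a link in $S^3$, then the link has at least $3-\chi(B)$ components.
\end{thm}

Hillman and Howie \cite{HH} studied the weight of $2$-orbifold groups in order to decide when surgery on a knot, in any dimension, can be Seifert fibred. They showed that $\pi_1(\RP^2(a_1,a_2,a_3))$ does not have weight one when $(a_1,a_2,a_3)$ satisfies an arithmetic condition. The condition holds for many triples but not for all, and the general case was left open. Theorem \ref{thm:orbifold} settles it.

\begin{cor}\label{cor:HH}
Let $a_1,\dots,a_m\ge 2$. The group $\pi_1(\RP^2(a_1,\dots,a_m))$ has weight one if and only if $m\le 1$, or $m=2$ and $\gcd(a_1,a_2)=1$.
\end{cor}

These results are deduced from a theorem on free products. Write $F_k$ for the free group of rank $k\ge 0$.

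\begin{thm}\label{thm:group}
Let $a_1,a_2,a_3\ge 2$, and let $Q$ be the quotient of
$$G=\Z/a_1*\Z/a_2*\Z/a_3*F_k$$
by the normal closure of $k+1$ elements. Then $Q\ne 1$. More precisely, if $Q$ is perfect, then there is a homomorphism $Q\to SO(3)$ whose composition with $G\to Q$ is injective on each $\Z/a_i$.
\end{thm}

The case $k=0$ is the Scott--Wiegold conjecture, proved by Howie \cite{Ho}. The theorem of Gerstenhaber and Rothaus \cite{GR} treats $k$ relators for any $k$. Theorem \ref{thm:group} allows one relator more, and this is best possible (Example \ref{exa:weight}).

We give two further applications. The first restricts toroidal surgeries which need not be Seifert fibred.

\begin{cor}\label{cor:toroidal}
Suppose that $K(r)=V\cup N$, where $V$ and $N$ meet along their common torus boundary and $V$ is Seifert fibred over a disk. If the fibre of $V$ has finite order in $H_1(N)$, then $V$ has at most two exceptional fibres.
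\end{cor}

The second is an analogue of Casson's observation that \cite{GR} forces certain contractible $4$-manifolds to have $1$-handles (see \cite[Problem 4.18]{Ki}).

\begin{cor}\label{cor:handles}
Let $W$ be a compact, simply connected, smooth $4$-manifold with $\chi(W)=2$. Suppose that $\partial W$ is either a connected sum of three lens spaces with non-trivial finite fundamental groups, or a Seifert fibred space over $\RP^2$ with at least three exceptional fibres. Then every handle decomposition of $W$ has a $1$-handle.
\end{cor}

Our strategy resembles that of Boyer, Gordon and Zhang \cite[\S\S 5--6]{BGZ}. They kill the fibre classes in a Dehn filling to reach a free product of cyclic groups or an amalgam of triangle groups, and then bend a representation of that group. The degree of a trace function on the resulting curve can be read off at its ideal points. This forces the curve to contain a character which also factors through a second filling. When the two slopes are at distance at least two, factoring is a single condition on a trace, so a curve is enough.

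For an integral surgery the meridian can normally generate, and killing it imposes three conditions. We therefore bend all the free factors at once, inside $SU(2)$, and read off the degree at the reducible points of the family. The use of the conjugation action of a circle and of signs at the reducible points is due to Howie \cite{Ho}, who built on Boyer's work \cite{Bo}. Treating unknowns in a compact group by a degree argument is due to \cite{GR}. The new step is to combine the two counts in one equivariant cohomology class, so that the unknowns never have to be solved for. Remark \ref{rem:root} explains why this matters for the projective plane.

We do not settle Question \ref{que} when the underlying surface is $S^2$. There Theorem \ref{thm:orbifold}(1) gives no information. A bound would follow if free products of sufficiently many finite cyclic groups had weight at least three, and we do not prove this.

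Section \ref{sec:examples} contains the examples, including the existence half of Theorem \ref{thm:main}. In \S\ref{sec:reductions} we put the relators of Theorem \ref{thm:group} into a normal form, and in \S\ref{sec:localization} we state the facts from equivariant cohomology that we need. The family of representations is constructed in \S\ref{sec:bending} and used to prove Theorem \ref{thm:group} in \S\ref{sec:proofgroup}. The remaining statements are deduced in \S\ref{sec:proofmain} and \S\ref{sec:proofcors}.

\section{Examples}\label{sec:examples}

The first example realizes every orbifold allowed by Theorem \ref{thm:main}. It is known (cf. \cite{MM}), and we include the verification.

\begin{exa}\label{exa:cable}
Let $p,q\ge1$ be coprime and let $J$ be the $(p,q)$-torus knot. Its exterior $E$ is Seifert fibred over $D^2(p,q)$, with fibre $\phi=pq\,\mu_J+\lambda_J$. Let $K$ be the cable of $J$ which runs twice longitudinally and $2pq+1$ times meridionally.

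The exterior of $K$ is the union of $E$ and a cable space. The cable space fibres over an annulus with one cone point of order $2$, and its fibre has slope $4pq+2$ on $K$. The slope $4pq$ is at distance $2$ from this fibre. Hence $K(4pq)=E\cup N$, where $N$ is Seifert fibred over $D^2(2,2)$. That is, $N$ is the twisted $I$-bundle over the Klein bottle.

The manifold $N$ is also a circle bundle over the M\"obius band. The fibre of this bundle is the unique slope on $\partial N$ of finite order in $H_1(N)$. In the homology of the cable space we have $\mu_J=2\mu_K$ and $\lambda_K=2\lambda_J$, so in $H_1(N)$,
$$2\phi=4pq\,\mu_K+\lambda_K=0.$$
Thus the two fibrations agree along $\partial E$, and $K(4pq)$ is Seifert fibred over $\RP^2(p,q)$.
\end{exa}

The bound of two exceptional fibres is also attained by hyperbolic knots \cite{EM}. Next we check that Theorem \ref{thm:group} cannot be improved.

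\begin{exa}\label{exa:weight}
Let $x_i$ generate $\Z/a_i$ and let $t_1,\dots,t_k$ be a basis of $F_k$. If $\gcd(a_1,a_2)=1$, then the relation $x_1x_2=1$ forces $x_1=x_2=1$. So the $k+2$ elements $x_1x_2,\,x_3,\,t_1,\dots,t_k$ normally generate $G$. For the same reason, $k+1$ elements normally generate $\Z/a_1*\Z/a_2*F_k$, so all three cyclic factors are needed.
\end{exa}

Finally, there are manifolds to which Corollary \ref{cor:handles} applies.

\begin{exa}
Let $a_1,a_2,a_3\ge2$ be pairwise coprime, and let $P$ be the quotient of $S^5\subset\C^3$ by the circle action with these weights. Then $\chi(P)=3$, and $P$ is smooth away from three points, each of which has a lens space as its link. The smooth locus is the quotient of the complement of three circles in $S^5$ by a free circle action, so it is simply connected. Remove conical neighbourhoods of the three points and neighbourhoods of two arcs joining them. What remains is a simply connected $4$-manifold $W$ with $\chi(W)=2$, bounded by a connected sum of lens spaces of orders $a_1,a_2,a_3$.
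\end{exa}

\section{Initial assumptions and reductions}\label{sec:reductions}

Let $G$ be as in Theorem \ref{thm:group}, with generators $x_1,x_2,x_3,t_1,\dots,t_k$ as in Example \ref{exa:weight}. Let $Q$ be the quotient of $G$ by the normal closure of $r_0,\dots,r_k$. If $Q$ is not perfect there is nothing to prove.

\begin{lemma}\label{lem:normal}
Suppose that $Q$ is perfect. Then $a_1,a_2,a_3$ are pairwise coprime. Further, the generators and relators can be chosen, without changing the subgroups $\Z/a_i$ or the quotient $Q$, so that in $H_1(G)$,
$$[r_0]=[x_1x_2x_3]\qquad\text{and}\qquad [r_j]=[t_j]\quad(1\le j\le k).$$
\end{lemma}

\begin{proof}
The $k+1$ classes $[r_j]$ generate
$$H_1(G)=\Z/a_1\oplus\Z/a_2\oplus\Z/a_3\oplus\Z^k.$$
If a prime $\ell$ divided two of the $a_i$, then $H_1(G)\otimes\Z/\ell$ would have dimension at least $k+2$. So the $a_i$ are pairwise coprime.

Consider the surjection $\Z^{k+1}\to\Z^k$ sending the $j$-th basis vector $e_j$ to the image of $[r_j]$ modulo torsion. After a change of basis in $\Z^{k+1}$, it sends $e_0$ to $0$ and $e_j$ to $[t_j]$ for $j\ge1$. Any change of basis is realized by Nielsen transformations of $(r_0,\dots,r_k)$, and these preserve the normal closure. We may therefore suppose that $[r_0]$ is a torsion class and that $[r_j]=[t_jg_j]$ for $j\geq 1$, where $g_j\in\langle x_1,x_2,x_3\rangle$.

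The assignment $x_i\mapsto x_i$, $t_j\mapsto t_jg_j$ is an automorphism of $G$. So we may replace $t_j$ by $t_jg_j$, and then $[r_j]=[t_j]$ for $j\ge 1$.

Now $[r_0]$ must generate the torsion subgroup of $H_1(G)$. Hence $[r_0]=[x_1^{m_1}x_2^{m_2}x_3^{m_3}]$ with $\gcd(m_i,a_i)=1$. Replacing each $x_i$ by $x_i^{m_i}$ gives the required form.
\end{proof}

Let $F$ be the free group on $x_1,x_2,x_3,t_1,\dots,t_k$, and lift each $r_j$ to a word $w_j\in F$. Multiplying $w_j$ by powers of the $x_i^{a_i}$ does not change its image in $G$. In this way we can alter the exponent sum of $x_i$ in $w_j$ by any multiple of $a_i$. It therefore suffices to prove Theorem \ref{thm:group} under the following conditions.

\begin{assumps}\label{assumps}\

$(1)$ The integers $a_1,a_2,a_3\ge2$ are pairwise coprime.

$(2)$ $Q=\langle x_1,x_2,x_3,t_1,\dots,t_k\mid x_1^{a_1},\,x_2^{a_2},\,x_3^{a_3},\,w_0,\dots,w_k\rangle$.

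$(3)$ $w_0\in x_1x_2x_3[F,F]$, and $w_j\in t_j[F,F]$ for $1\le j\le k$.
\end{assumps}

\section{Equivariant localization}\label{sec:localization}

References for this section are \cite{AB} and \cite{BV}. We write $H^*_{S^1}$ for Borel equivariant cohomology with rational coefficients. Then $H^*_{S^1}(\mathrm{pt})=\Q[u]$, where $u$ has degree $2$ and is the equivariant Euler class of $\C$ with the weight one action.

If $S^1$ acts smoothly on a closed oriented manifold $X$, there is a $\Q[u]$-linear integration map
$$\int_X:H^{d}_{S^1}(X)\to H^{d-\dim X}_{S^1}(\mathrm{pt}).$$
In particular, $\int_X\kappa=0$ when $\kappa$ has degree less than $\dim X$.

\begin{thm}[Atiyah--Bott, Berline--Vergne]\label{thm:ABBV}
Let $S^1$ act smoothly on a closed oriented manifold $X$. Orient each component $Y$ of the fixed set and its normal bundle $\nu_Y$ compatibly with $X$. Then for every $\kappa\in H^*_{S^1}(X)$,
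$$\int_X\kappa=\sum_Y\int_Y\frac{\kappa|_Y}{e(\nu_Y)}\qquad\text{in }\Q[u,u^{-1}],$$
where $e$ denotes the equivariant Euler class.
\end{thm}

We also use a standard property of Thom classes. Let $S^1$ act trivially on $\mathbb R^k$ and with weight one on $\C^k$. Then the equivariant Thom class of $\mathbb R^k\oplus\C^k$ restricts to $u^k$ times the Thom class of $\mathbb R^k$.

\section{Bending representations of free products of cyclic groups}\label{sec:bending}

\subsection{The family}

Identify $SU(2)$ with the unit quaternions in $\C\oplus\C\bj$, where $\C$ is spanned by $1$ and $\bi$. Let $S^2$ be the sphere of unit imaginary quaternions and let $T=\{e^{\bi\varphi}\}$. For $0<\vartheta<\pi$, set
$$C(\vartheta)=\{\cos\vartheta+(\sin\vartheta)\,v: v\in S^2\}.$$
This is the conjugacy class of $e^{\bi\vartheta}$. Its elements map to rotations through $2\vartheta$ in $SO(3)=SU(2)/\{\pm1\}$.

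Given $\theta=(\theta_1,\theta_2,\theta_3)\in(0,\pi)^3$, define
$$X=X(\theta)=C(\theta_1)\times C(\theta_2)\times C(\theta_3)\times SU(2)^k.$$
This is a closed manifold of dimension $3k+6$. We regard a point of $X$ as a homomorphism $F\to SU(2)$, with coordinates the images of $x_1,x_2,x_3,t_1,\dots,t_k$. Each $w\in F$ then defines a smooth map $w:X\to SU(2)$.

Suppose that $\theta_i=\pi n_i/a_i$ with $\gcd(n_i,a_i)=1$. Then each point of $X$ induces a representation $G\to SO(3)$ which is injective on each $\Z/a_i$. These representations are obtained from the diagonal one $x_i\mapsto e^{\bi\theta_i}$, $t_j\mapsto 1$ by bending along the trivial edge groups of the free product. That is, the cyclic factors are conjugated independently and the stable letters $t_j$ vary freely.

\subsection{The reducible points}

The circle $S^1=T/\{\pm1\}$ acts on the quaternions by conjugation. Since
$$e^{\bi\varphi}(z+z'\bj)e^{-\bi\varphi}=z+e^{2\bi\varphi}z'\bj,$$
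it fixes $\C$ and acts on $\C\bj$ with weight one. It acts diagonally on $X$, and each map $w:X\to SU(2)$ is equivariant.

Orient $S^2$ so that its tangent plane $\C\bj$ at $\bi$ has the complex orientation. The tangent plane at $-\bi$ then has the opposite orientation. So the class $\omega=e(TS^2)\in H^2_{S^1}(S^2)$ satisfies
\begin{equation}\label{eq:omega}
\omega|_{\bi}=u,\qquad\omega|_{-\bi}=-u.
\end{equation}
Orient $C(\vartheta)$ by its identification with $S^2$. The normal bundle of $T$ in $SU(2)$ is the product bundle with fibre $\C\bj$. Orient $SU(2)$ by a fixed orientation of $T$ together with the complex orientation of $\C\bj$, and give $X$ the product orientation.

For $s=(s_1,s_2,s_3)\in\{\pm1\}^3$, write $s\cdot\theta=s_1\theta_1+s_2\theta_2+s_3\theta_3$.

\begin{lemma}\label{lem:fixed}
The fixed set of $S^1$ in $X$ consists of the eight tori
$$Y_s=\{(e^{\bi s_1\theta_1},e^{\bi s_2\theta_2},e^{\bi s_3\theta_3})\}\times T^k,\qquad s\in\{\pm1\}^3.$$
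Orient each $Y_s$ as $T^k$, and suppose that Assumption \ref{assumps}(3) holds. Then

$(1)$ $e(\nu_{Y_s})=s_1s_2s_3\,u^{k+3}$;

$(2)$ $w_0$ is constant on $Y_s$, with value $e^{\bi\, s\cdot\theta}$;

$(3)$ $(w_1,\dots,w_k)$ restricts to the identity map from $Y_s=T^k$ to $T^k$.
\end{lemma}

\begin{proof}
The fixed set in $SU(2)$ is $T$, and $T\cap C(\vartheta)=\{e^{\pm\bi\vartheta}\}$. This gives the description of the fixed set in $X$.

The normal bundle of $Y_s$ is a sum of $k+3$ trivial plane bundles. By \eqref{eq:omega}, the one tangent to $C(\theta_i)$ has Euler class $s_iu$. Each of the other $k$ has Euler class $u$. This proves (1).

A point of $Y_s$ is a homomorphism into the abelian group $T$, so it kills $[F,F]$. Hence (2) and (3) follow from Assumption \ref{assumps}(3).
\end{proof}

\subsection{The choice of angles}

Call $\theta$ \emph{generic} if $s\cdot\theta\notin\pi\Z$ for all $s\in\{\pm1\}^3$. For generic $\theta$ put
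$$f(s)=\sgn\sin(s\cdot\theta)\qquad\text{and}\qquad D(\theta)=\sum_{s\in\{\pm1\}^3}s_1s_2s_3\,f(s).$$
The following choice of angles is in the spirit of the one in \cite{Ho}.

\begin{lemma}\label{lem:angles}
If $a_1,a_2,a_3\ge2$ are pairwise coprime, then there are integers $n_i$ with $0<n_i<a_i$ and $\gcd(n_i,a_i)=1$ such that $\theta=(\pi n_1/a_1,\pi n_2/a_2,\pi n_3/a_3)$ is generic and $D(\theta)\ne0$.
\end{lemma}

\begin{proof}
Set
$$n_i=\begin{cases}(a_i-1)/2&\text{if $a_i$ is odd,}\\ 1&\text{if $a_i=2$,}\\ a_i/2-1&\text{if $a_i\equiv0\pmod 4$,}\\ a_i/2-2&\text{if $a_i\equiv 2\pmod 4$ and $a_i\ge6$.}\end{cases}$$
In the last two cases $n_i$ is odd and $a_i-2n_i$ is $2$ or $4$. Thus $\gcd(n_i,a_i)=1$ in all cases.

If $s\cdot\theta\in\pi\Z$, then $\sum s_in_i/a_i$ is an integer. Multiplying by $a_2a_3$ shows that $a_1$ divides $n_1a_2a_3$, which is false. So $\theta$ is generic.

We have $\pi/3\le\theta_i<\pi/2$ when $a_i$ is odd, and $\pi/6\le\theta_i\le\pi/2$ when $a_i$ is even. At most one $a_i$ is even. We claim that each $\theta_i$ is less than the sum of the other two angles. If $a_i$ is odd, then $\theta_i<\pi/2$ and that sum is at least $\pi/6+\pi/3$. If $a_i$ is even, then $\theta_i\le\pi/2$ and that sum is at least $2\pi/3$. This proves the claim.

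It follows that if exactly one entry of $s$ is $-1$, then $0<s\cdot\theta<\pi$, and so $f(s)=1$. Since $s_1s_2s_3f(s)$ is unchanged when $s$ is replaced by $-s$,
$$D(\theta)=2\big(f(1,1,1)-3\big)\in\{-4,-8\}.\qedhere$$
\end{proof}

\section{The proof of Theorem \ref{thm:group}}\label{sec:proofgroup}

The theorem will follow from Lemma \ref{lem:angles} and the next proposition.

\begin{prop}\label{prop:solution}
Suppose that $w_0,\dots,w_k\in F$ satisfy Assumption \ref{assumps}(3), that $\theta$ is generic, and that $D(\theta)\ne0$. Then there is a point of $X(\theta)$ at which
$$w_0=\pm1\qquad\text{and}\qquad w_1=\dots=w_k=1.$$
\end{prop}

\begin{proof}
Let $\mathbf 1$ be the identity element of $SU(2)^k$, and set
$$\Phi=(w_1,\dots,w_k):X\to SU(2)^k,\qquad Z=\Phi^{-1}(\mathbf 1),\qquad U=X-w_0^{-1}(\{\pm1\}).$$
The set $Z$ is closed, the set $U$ is open, and both are $S^1$-invariant. We make no transversality assumption on $\Phi$. (When $k=0$, the group $SU(2)^k$ is a point and $Z=X$.) Suppose, for a contradiction, that $Z\subset U$.

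On $U$ the imaginary part of $w_0$ does not vanish, so there is an equivariant map
$$\psi=\frac{\operatorname{Im}w_0}{|\operatorname{Im}w_0|}:U\to S^2.$$
Let $\tau\in H^{3k}_{S^1}(SU(2)^k,SU(2)^k-\{\mathbf 1\})$ be the equivariant Thom class of the point $\mathbf 1$, and form the product
$$\psi^*\omega\smile(\Phi|_U)^*\tau\in H^{3k+2}_{S^1}(U,U-Z).$$
Since $Z\subset U$, excision identifies this group with $H^{3k+2}_{S^1}(X,X-Z)$. Let $\kappa\in H^{3k+2}_{S^1}(X)$ be the image of the product. Its degree is less than $\dim X=3k+6$, so
\begin{equation}\label{eq:zero}
\int_X\kappa=0.
\end{equation}

Now we restrict $\kappa$ to the fixed tori. By Lemma \ref{lem:fixed}(2), $w_0$ takes the value $e^{\bi\,s\cdot\theta}$ on $Y_s$. This is not $\pm1$, because $\theta$ is generic. Thus $Y_s\subset U$, and $\psi$ is constant on $Y_s$ with value $f(s)\,\bi$. By \eqref{eq:omega},
$$\psi^*\omega|_{Y_s}=f(s)\,u.$$

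Near $\mathbf 1$, the pair $(SU(2)^k,T^k)$ is equivariantly diffeomorphic to $(\mathbb R^k\oplus\C^k,\mathbb R^k)$, with weight one on $\C^k$. Hence $\tau$ restricts on $T^k$ to $u^k$ times the Thom class of the point $\mathbf 1\in T^k$. By Lemma \ref{lem:fixed}(3), $\Phi$ maps $Y_s$ to $T^k$ by the identity. Therefore
$$\kappa|_{Y_s}=f(s)\,u^{k+1}\,\eta_s,$$
where $\eta_s\in H^k(Y_s)$ is the class with $\int_{Y_s}\eta_s=1$.

Theorem \ref{thm:ABBV} and Lemma \ref{lem:fixed}(1) now give
$$\int_X\kappa=\sum_s\frac{f(s)\,u^{k+1}}{s_1s_2s_3\,u^{k+3}}=\frac{D(\theta)}{u^2}\ne0,$$
contrary to \eqref{eq:zero}. So $Z$ is not contained in $U$, and any point of $Z-U$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
By \S\ref{sec:reductions} we may suppose that Assumptions \ref{assumps} hold. Choose $\theta$ as in Lemma \ref{lem:angles}. Let $\rho:F\to SU(2)$ be a point of $X(\theta)$ given by Proposition \ref{prop:solution}, and let $\bar\rho$ be its projection to $SO(3)$.

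The element $\bar\rho(x_i)$ is a rotation through $2\pi n_i/a_i$, so it has order exactly $a_i$. Also $\bar\rho(w_j)=1$ for $0\le j\le k$. Thus $\bar\rho$ induces a homomorphism $Q\to SO(3)$ which is injective on each $\Z/a_i$. In particular $Q\ne1$.
\end{proof}

\begin{rem}\label{rem:root}
For $\RP^2(a_1,a_2,a_3)$ there is one unknown $t$, subject to the relation $t^2=x_1x_2x_3$. If the product $x_1x_2x_3$ never equals $-1$ on $C(\theta_1)\times C(\theta_2)\times C(\theta_3)$, then $t$ can be chosen as a continuous square root, and one is back in the setting of \cite{Ho}. Such angles need not exist. For $(a_1,a_2,a_3)=(2,3,5)$ and any $\theta_i\in(0,\pi)\cap(\pi/a_i)\Z$, the angle of $x_1x_2$ takes every value in $[\pi/6,5\pi/6]$. This interval contains $\pi-\theta_3$, so $-1$ is always attained.

At such a point $t$ ranges over the whole sphere $C(\pi/2)$. In $SO(3)$ these are the representations of the free product of a triangle group with $\Z/2$ which are obtained by bending one factor against the other. Proposition \ref{prop:solution} keeps this bending locus in the family, and so it places no corresponding restriction on the angles.
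\end{rem}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:orbifold}}\label{sec:proofmain}

We use Theorem \ref{thm:group} in the following form. Note that passing to a quotient does not increase weight.

\begin{lemma}\label{lem:weight}
Let $a_1,a_2,a_3\ge2$. The quotient of $\Z/a_1*\Z/a_2*\Z/a_3*F_k$ by the normal closure of one element has weight at least $k+1$.
\end{lemma}

\begin{proof}
If $k$ elements normally generated the quotient, then $k+1$ elements would normally generate the free product. This contradicts Theorem \ref{thm:group}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbifold}]
Put $k=2-\chi(B)$, and let $a_1,\dots,a_m$ be the orders of the cone points. Then
$$\pi_1(\mathcal B)=\langle x_1,\dots,x_m,t_1,\dots,t_k\mid x_1^{a_1},\dots,x_m^{a_m},\ x_1\cdots x_m=R\rangle,$$
where $R=[t_1,t_2]\cdots[t_{k-1},t_k]$ if $B$ is orientable and $R=t_1^2\cdots t_k^2$ otherwise. Killing $x_4,\dots,x_m$ gives a group as in Lemma \ref{lem:weight}. So the weight is at least $k+1=3-\chi(B)$, which proves (1).

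For (2), kill the $k+1$ elements $t_1,\dots,t_k,x_1x_2$. Since $\gcd(a_1,a_2)=1$, we get $x_1=x_2=1$. The last relation becomes $x_3=1$ or $x_3x_4=1$. In either case coprimality shows that the quotient is trivial.

The fundamental group of a Seifert fibred space over $\mathcal B$ maps onto $\pi_1(\mathcal B)$, so (3) follows from (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HH}]
If $m\ge3$, the weight is at least $2$ by Theorem \ref{thm:orbifold}(1). If $m\le1$, the group is non-trivial and cyclic. If $m=2$, the group is
$$\langle x_1,x_2,t\mid x_1^{a_1},\,x_2^{a_2},\ x_1x_2=t^2\rangle.$$
When $\gcd(a_1,a_2)=1$, it is non-trivial and is normally generated by $t$. When a prime $\ell$ divides both $a_1$ and $a_2$, its first homology with $\Z/\ell$ coefficients has dimension $2$, so its weight is at least $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $K(r)$ is Seifert fibred over $\mathcal B$ and that the underlying surface $B$ is not $S^2$. The groups $\pi_1(\mathcal B)$ and $\pi_1(B)$ are quotients of $\pi_1(K(r))$, so they have weight at most one. Thus $H_1(B)$ is cyclic, and $B=\RP^2$. By Corollary \ref{cor:HH}, $\mathcal B=\RP^2(p,q)$ for coprime $p,q\ge1$. Conversely, Example \ref{exa:cable} realizes each of these orbifolds.
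\end{proof}

\section{The proofs of Corollaries \ref{cor:toroidal} and \ref{cor:handles}}\label{sec:proofcors}

\begin{proof}[Proof of Corollary \ref{cor:toroidal}]
Suppose that $V$ has at least three exceptional fibres, and let $a_1,a_2,a_3$ be the multiplicities of three of them. Let $\phi$ be the fibre class in $\pi_1(\partial V)$. Killing $\phi$ and the remaining exceptional fibres gives an epimorphism
$$\pi_1(V)\to\Z/a_1*\Z/a_2*\Z/a_3.$$
There is a basis $\{\phi,\sigma\}$ of $\pi_1(\partial V)$ for which $\sigma$ maps to $x_1x_2x_3$.

Since $N$ has torus boundary, there is an epimorphism $\pi_1(N)\to\Z=\langle t\rangle$. It kills $\phi$, because $\phi$ has finite order in $H_1(N)$. Let $t^d$ be the image of $\sigma$. By van Kampen's theorem the two maps combine to give an epimorphism
$$\pi_1(K(r))\to\langle x_1,x_2,x_3,t\mid x_1^{a_1},\,x_2^{a_2},\,x_3^{a_3},\ x_1x_2x_3=t^d\rangle.$$
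The target has weight at least $2$ by Lemma \ref{lem:weight}. This is impossible, as $\pi_1(K(r))$ has weight at most one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:handles}]
Suppose that $W$ has a handle decomposition without $1$-handles. It then has exactly one $0$-handle. Since $W$ is connected and $\partial W\ne\emptyset$, we may cancel any $4$-handles against $3$-handles. Let $k$ be the number of $3$-handles that remain. As $\chi(W)=2$, there are $k+1$ handles of index $2$.

Turning the decomposition upside down presents the trivial group $\pi_1(W)$ as the quotient of $\pi_1(\partial W)*F_k$ by the normal closure of $k+1$ elements. If $\partial W$ is a connected sum of three lens spaces, this contradicts Theorem \ref{thm:group}.

In the Seifert case, $\pi_1(\partial W)*F_k$ maps onto $\pi_1(\RP^2(a_1,a_2,a_3))*F_k$ for some $a_1,a_2,a_3\ge 2$. The latter is a quotient of $\Z/a_1*\Z/a_2*\Z/a_3*F_{k+1}$ by one relator. Its weight is at least $k+2$ by Lemma \ref{lem:weight}, which is again a contradiction.
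\end{proof}

\end{document}
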